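\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Cov}{Cov}
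\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cauchy}{Cauchy}
\DeclareMathOperator{\erf}{erf}

\begin{document}
\title[Universality of Cauchy statistics]{Nonlinear stochastic heat equations, strong noise, and the universality of Cauchy statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the driftless stochastic heat equation on $\R^d$, in any dimension, with a positive nonlinear noise coefficient whose slopes at $\pm\infty$ exceed the critical noise strength. We prove that its unique stationary solution converges at large scales to a $1$-stable white noise, which is Cauchy white noise when the two slopes agree. We also find the exact tail asymptotics of all linear combinations of its values, with coefficients of either sign. Apart from the two slopes, these limits depend on the nonlinearity through a single positive number. For space-time white noise the tails are given explicitly by the Brown--Resnick process. The proofs use size-biasing, association, and a conserved flux.
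\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Fix $d\ge1$ and a space-time white noise $\dif W$ on $\R\times\R^d$, with filtration $(\F_t)$. The noise $\dif U_t=\phi*\dif W_t$ is white in time and has spatial covariance $R=\phi*\phi$.

\begin{assumption}\label{a:noise}
Either $\phi$ is a nonzero, nonnegative, even function in $C_c^\infty(\R^d)$, or $d=1$ and $\phi=R=\delta_0$.
\end{assumption}

Our subject is the nonlinear stochastic heat equation
\begin{equation}\label{eq:spde}
\dif v_t(x)=\tfrac12\Delta v_t(x)\,\dif t+\sigma(v_t(x))\,\dif U_t(x),\qquad x\in\R^d .
\end{equation}
We will compare it with the multiplicative equation
\begin{equation}\label{eq:mshe}
\dif u^\beta_t=\tfrac12\Delta u^\beta_t\,\dif t+\beta u^\beta_t\,\dif U_t,\qquad u_0^\beta\equiv1 .
\end{equation}
There is a critical value $\beta_{\mathrm c}$ such that $(u_t^\beta(0))_{t\ge0}$ is uniformly integrable for $\beta<\beta_{\mathrm c}$ and tends to zero in probability for $\beta>\beta_{\mathrm c}$. One has $\beta_{\mathrm c}=0$ exactly when $d\le2$; see \cite[Proposition 1.3]{DM}. Assumption~\ref{a:noise} and the next one are standing hypotheses.

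\begin{assumption}\label{a:sigma}
The function $\sigma\colon\R\to(0,\infty)$ is $C^1$, and $\sigma'(z)\to\pm\beta_\pm$ as $z\to\pm\infty$, where $\beta_+,\beta_-\in(\beta_{\mathrm c},\infty)$.
\end{assumption}

No quantitative condition is placed on $\sigma$ on bounded sets. It may, for instance, equal a tiny constant on a huge interval.

Dunlap and Mukherjee \cite{DM} studied the linear equation with noise term $\beta v\,\dif U+\alpha\,\dif V$, where $V$ is an independent copy of $U$. For $R=\delta_0$ this is equivalent to \eqref{eq:spde} with $\sigma(z)=(\alpha^2+\beta^2z^2)^{1/2}$. They discovered that, under strong noise, positive averages of the stationary solution are exactly Cauchy distributed. They predicted qualitatively similar behavior for nonlinear equations, and asked whether combinations with mixed signs show any universality. Their argument uses a planar conformal martingale, which has no counterpart for general $\sigma$. We address both questions.

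\begin{itemize}
\item The stationary solution of \eqref{eq:spde} (Theorem~\ref{t:stat}) has Cauchy tails $c_\pm/s$, with a formula for $c_\pm$. The tails of signed combinations are universal up to one common factor (Theorem~\ref{t:tails}).
\item At large scales the stationary solution converges to a $1$-stable white noise. If $\beta_+=\beta_-$, then all centered macroscopic averages, signed or not, become Cauchy (Theorem~\ref{t:white}).
\item For $R=\delta_0$ the universal quantities can be computed (Theorem~\ref{t:BR}).
\end{itemize}

Earlier work on invariant measures for \eqref{eq:spde} has mostly concerned weak noise in $d\ge3$, where second moments stay bounded \cite{TZ,GuLi,CE,JKKM}. In that regime there is an invariant measure for each value of the mean, and for small noise the large-scale fluctuations are of Edwards--Wilkinson type \cite{GuLi}. At any noise strength, averages on scale $L$ are asymptotically Gaussian for fixed time \cite{HNV}, and indeed for times $o(\log L)$ \cite{CKNP}. Stable fluctuations at later times have been expected for the multiplicative equation; see the discussion in \cite{KKY}, which treats a time-independent potential. Our stable limit holds at all times beyond a constant multiple of $\log L$. In finite dimensions, power tails for asymptotically linear recursions go back to Kesten \cite{Kes} and Goldie \cite{Gol}. Here infinitely many sites interact, the equation remains nonlinear at infinity when the solution changes sign, and no rate is assumed for the convergence of $\sigma'$.

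\subsection{Main results}
Put $\|f\|_{(\lambda)}=\sup_x\e^{-\lambda|x|}|f(x)|$, and call a continuous $f$ \emph{tempered} if this is finite for all $\lambda>0$. Let $v^f$ be the solution of \eqref{eq:spde} with $v_0^f=f$, and let $Q=[-\frac12,\frac12]^d$. The first theorem supplies the object of study.

\begin{thm}\label{t:stat}
Equation \eqref{eq:spde} has a tempered, adapted, space-time stationary solution $(\tilde v_t)_{t\in\R}$. There are $\lambda,c,C>0$ such that, for all tempered $f$ and $t\ge1$,
\begin{equation}\label{eq:sync}
\E\sup_Q|v^f_t-\tilde v_t|^{1/8}\le C(1+\|f\|_{(\lambda)})\e^{-ct}.
\end{equation}
In particular, the law of $\tilde v_0$ is the only invariant probability measure on tempered functions.
\end{thm}

We need two quantities attached to the linear problem \eqref{eq:mshe}. For a compactly supported finite signed measure $\mu$, set
\[
m_\beta(t)=\E[u_t^\beta(0)\log u_t^\beta(0)],\qquad \ell_\beta(\mu)=\lim_{t\to\infty}\E\la u^\beta_t,\mu\ra^+ .
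\]
The limit exists because, by time reversal, $\la u_t^\beta,\mu\ra$ has the one-time marginals of an $L^1$-bounded martingale.

\begin{thm}\label{t:tails}
The limits
\[
J=\lim_{t\to\infty}\frac{\E|v_t^0(0)|}{2t},\qquad \kappa(\beta_\pm)=\lim_{t\to\infty}\frac{m_{\beta_\pm}(t)}t
\]
exist in $(0,\infty)$. Let $c_\pm=J/\kappa(\beta_\pm)$. For every compactly supported finite signed measure $\mu$,
\begin{equation}\label{eq:tails}
\lim_{s\to\infty}s\,\PP(\la\tilde v_0,\mu\ra>s)=c_+\ell_{\beta_+}(\mu)+c_-\ell_{\beta_-}(-\mu).
\end{equation}
In particular, $\PP(\pm\tilde v_0(x)>s)\sim c_\pm/s$.
\end{thm}

Our main result is the following scaling limit. The law $\Cauchy(a)$ has characteristic function $\e^{-a|\xi|}$.

\begin{thm}\label{t:white}
There are constants $b_L$ such that, for every bounded measurable $\varphi$ of compact support, the averages
\[
S_L(\varphi)=L^{-d}\int\varphi(x/L)\,(\tilde v_0(x)-b_L)\,\dif x
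\]
satisfy
\begin{equation}\label{eq:white}
\lim_{L\to\infty}\E\,\e^{\ii S_L(\varphi)}=\exp\Big\{-\frac\pi2(c_++c_-)\int|\varphi|-\ii(c_+-c_-)\int\varphi\log|\varphi|\Big\}.
\end{equation}
Thus, if $\beta_+=\beta_-$, then $S_L(\varphi)$ converges in law to $\Cauchy(\pi c_+\int|\varphi|)$. If $\sigma$ is even, one can take $b_L=0$. There is a constant $C$ such that the same conclusions hold with $v^f_{t_L}$ in place of $\tilde v_0$, whenever $f$ is bounded and continuous and $t_L\ge C\log L$.
\end{thm}

Since $S_L$ is linear, the convergence holds jointly for finitely many test functions. The skewness $(c_+-c_-)/(c_++c_-)$ of the limit depends on $\sigma$ only through $\beta_\pm$.

\subsubsection*{Space-time white noise}
Let $B$ be a standard two-sided Brownian motion. The function $x\mapsto\e^{\beta B(x)-\beta^2|x|/2}$ is the spectral process of the max-stable process of Brown and Resnick \cite{BR}.

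\begin{thm}\label{t:BR}
If $d=1$ and $R=\delta_0$, then for all $\beta>0$,
\[
\kappa(\beta)=\frac{\beta^4}{12},\qquad \ell_\beta(\mu)=\E\Big(\int\e^{\beta B(x)-\beta^2|x|/2}\,\mu(\dif x)\Big)^+ .
\]
In particular, $c_+/c_-=(\beta_-/\beta_+)^4$.
\end{thm}

\begin{rem}
For $R=\delta_0$ and $\sigma(z)=(\alpha^2+\beta^2z^2)^{1/2}$, we have $\tilde v_0(0)\sim\Cauchy(\alpha/\beta)$ by \cite{DM}. Hence $c_\pm=\alpha/(\pi\beta)$, and the tails of all signed combinations in that model are explicit. For example,
\[
\PP(|\tilde v_0(x)-\tilde v_0(0)|>s)\sim\frac{4\alpha}{\pi\beta s}\erf\big(\beta\sqrt{|x|/8}\big),\qquad x\neq0 .
\]
\end{rem}

\begin{rem}
By the weak noise results quoted above, some lower bound on $\beta_\pm$ is necessary when $d\ge3$. We do not treat slopes equal to $\beta_{\mathrm c}$. At a fixed spatial scale we determine the tails of signed combinations, but not their full laws.
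\end{rem}

\subsection{Origin of the Cauchy tails}
The following picture is heuristic and is not used in the proofs. Equation \eqref{eq:spde} conserves the mean, and the noise creates positive and negative mass at the same rate $J$. In equilibrium this mass must cross every level $s$ at rate $J$. At large positive values the equation is nearly linear, and the logarithm of the height seen by a tagged piece of mass increases at speed $\kappa(\beta_+)$. So each unit interval of $\log s$ carries mass $J/\kappa(\beta_+)$, which corresponds to the density $c_+s^{-2}$. Strong noise also keeps tall peaks bounded in width, so distant regions contribute independently.

\subsection*{Organization of the paper}
Section~\ref{s:prelim} contains finite-time estimates. Section~\ref{s:stat} shows that tagged mass escapes to infinity and deduces Theorem~\ref{t:stat}. Section~\ref{s:flux} bounds the tails and proves that $J>0$. Theorems~\ref{t:tails}, \ref{t:white} and~\ref{t:BR} are proved in Sections~\ref{s:tail}, \ref{s:white} and~\ref{s:BR}. The hypothesis $\beta_\pm>\beta_{\mathrm c}$ enters through a single entropy estimate, proved in Appendix~\ref{s:app}.

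\section{Linear equations and the linearization at infinity}\label{s:prelim}

For $k\in\mathbb Z^d$ let $Q_k=k+Q$ and $[f]_k=\int_{Q_k}f$. Let $\cP$ be the set of probability measures on $Q$. We write $G_t$ for the heat kernel and its semigroup, $\|\cdot\|_p$ for the norm of $L^p(\PP)$, and $\|g\|_R=\|\phi*g\|_{L^2(\R^d)}$. Put $\mathsf L=\sup|\sigma'|$. Constants in the estimates of Sections~\ref{s:prelim} and~\ref{s:stat} do not depend on the initial data.

The function $-v$ solves \eqref{eq:spde} with coefficient $\sigma(-\,\cdot)$ and noise $-U$. This symmetry exchanges $\beta_+$ and $\beta_-$. We usually argue for the positive side and choose constants that work for both.

\subsection{Standard facts}
We use the solution theory and positivity results of \cite{Shi,CD,CHuang}, for initial measures of at most exponential growth. For a predictable field $b$ with $|b|\le\mathsf L$, let $Z_t^b\mu$ solve $\dif w=\frac12\Delta w\,\dif t+bw\,\dif U$ with $w_0=\mu$. The map $Z_t^b$ is linear and preserves positivity, and $\E Z_t^b\mu=G_t\mu$. We have $v^f-v^g=Z^b(f-g)$ with $b$ a difference quotient of $\sigma$, so \eqref{eq:spde} preserves order.

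Let $p\ge2$. If $\dif w=\frac12\Delta w\,\dif t+h\,\dif U$, $w_0=\mu$, and $\|h_t(x)\|_p\le\mathsf L\|w_t(x)\|_p+G_t\nu(x)$, then
\begin{equation}\label{eq:mom}
\|w_t(x)\|_p\le C\e^{Ct}G_t(|\mu|+\nu)(x).
\end{equation}
This follows from the Burkholder inequality and Gronwall's lemma. When $R=\delta_0$ one uses
\[
G_{t-s}(x-z)G_s(z-y)\le(s^{-1/2}+(t-s)^{-1/2})G_t(x-y).
\]
In particular \eqref{eq:mom} applies to $Z^b\mu$ with $\nu=0$. Setting $a=(\sigma(v^f)-\sigma(0))/v^f$, with $0/0=0$, we obtain
\begin{equation}\label{eq:dec}
v_t^f=Z^a_tf+r_t,\qquad \|r_t(x)\|_p\le C\e^{Ct},
\end{equation}
where $\dif r=\frac12\Delta r\,\dif t+(ar+\sigma(0))\dif U$ and $r_0=0$. Since $|\sigma(z)-\beta_+z|\le\eps z+C_\eps$ for $z\ge0$, we also get, for fixed $t$ and every $\eps>0$,
\begin{equation}\label{eq:approx}
\|v_t^f(x)-Z_t^{\beta_+}f(x)\|_p\le\eps G_tf(x)+C_{\eps}\qquad\text{if }f\ge0 .
\end{equation}
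For $t$ in a compact subset of $(0,\infty)$, Kolmogorov's criterion gives
\begin{equation}\label{eq:hol}
\big\|\,\|Z_t^b\mu\|_{C^{1/4}(Q)}\big\|_p\le C\int\e^{-4|y|}\,|\mu|(\dif y),\qquad \big\|\,\|r_t\|_{C^{1/4}(Q)}\big\|_p\le C .
\end{equation}
If $b_n-b_n'\to0$ in probability at each point of $(0,\infty)\times\R^d$, then for each $t$ and $k$,
\begin{equation}\label{eq:stab}
\sup_{\mu\in\cP}\big\|[Z_t^{b_n}\mu-Z_t^{b_n'}\mu]_k\big\|_2\to0 .
\end{equation}
Indeed, it is enough to take $\mu=\delta_y$ and apply Gronwall's lemma and dominated convergence to $\int\|Z_t^{b_n}\delta_y(x)-Z_t^{b'_n}\delta_y(x)\|_2^2\,G_t(x-y)^{-1}\dif x$. It follows that $\partial_\tau[v_t^{\tau f}]_k=[Z_t^bf]_k$ in $L^2$, where $b=\sigma'(v^{\tau f})$.

For constant $\beta$, the operator $Z^\beta_t$ has a positive continuous kernel $Z_t^\beta(y,x)$ that satisfies the Chapman--Kolmogorov equation and has the same law as its transpose. For fixed $t$, the ratio $Z_t^\beta(y,x)/G_t(x-y)$ has moments of all real orders, bounded uniformly in $x,y$. These facts come from the Feynman--Kac formula when $R$ is smooth, and from \cite{AJRS,MF} when $R=\delta_0$. By Jensen's inequality,
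\begin{equation}\label{eq:neg}
\|1/Z_t^\beta\mu(x)\|_p\le C/G_t\mu(x)\qquad\text{for }\mu\ge0 .
\end{equation}

Finally, for deterministic $f$, $\mu\ge0$ and $\beta>0$, the fields $v^f$ and $Z^\beta\mu$ are jointly \emph{associated}: increasing functionals of them are nonnegatively correlated. Indeed, their Malliavin derivatives solve linear equations with the nonnegative data $\sigma(v_s^f)\phi(\cdot-y)$ and $\beta(Z_s^\beta\mu)\phi(\cdot-y)$. They are therefore nonnegative, and the Clark--Ocone formula gives the claim, as in \cite[Appendix]{CKNP}. Association is preserved under limits in law.

\subsection{Three lemmas}
The first lemma is a convex comparison in the spirit of \cite{CFG}.

\begin{lem}\label{l:neg}
For fixed $t>0$ we have $\E\big([Z_t^b\mu]_k^{-1}\big)\le C\e^{C|k|^2}$, uniformly in $b$ and $\mu\in\cP$.
\end{lem}

\begin{proof}
Let $w_s=Z_s^b\mu$, and let $w'_s=Z_s^{\mathsf L}\one_{Q_k}$ be driven by an independent noise. With $\psi(z)=(z+\eps)^{-1}$, put $\Gamma(s,s')=\E\psi(\la w_s,G_{t-s-s'}w'_{s'}\ra)$. By It\^o's formula,
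\[
(\partial_s-\partial_{s'})\Gamma=\tfrac12\E\Big[\psi''(\cdots)\Big(\|b_sw_s\,G_{t-s-s'}w'_{s'}\|_R^2-\mathsf L^2\|w'_{s'}\,G_{t-s-s'}w_s\|_R^2\Big)\Big].
\]
Because $R\ge0$, the limit of the right side as $s+s'\uparrow t$ is nonpositive. Integrate along $s+s'=t'$ and let $t'\uparrow t$, using \eqref{eq:mom} for domination. This gives $\Gamma(t,0)\le\Gamma(0,t)$. By Jensen's inequality and \eqref{eq:neg}, $\Gamma(0,t)\le C/[G_t\mu]_k$. Now let $\eps\to0$.
\end{proof}

Let $N_j(f)=\int\e^{-|y-j|}f^-(y)\,\dif y$. Call $Q_j$ \emph{$K$-high} for $f$ if $[f^+]_j\ge K(1+N_j(f))$.

\begin{lem}\label{l:lin}
Suppose $Q$ is $K$-high for $f$, and let $b$ be either $\sigma'(v^f)$ or the field $a$ of \eqref{eq:dec}. For fixed $t$ and $k$, we have $\|[Z_t^b\mu-Z_t^{\beta_+}\mu]_k\|_2\to0$ as $K\to\infty$, uniformly in $f$ and $\mu\in\cP$.
\end{lem}

\begin{proof}
Write $f^+\one_Q=m\nu$ with $\nu\in\cP$, and let $g=m\nu-f^-\le f$. Fix $s>0$ and $x$. By \eqref{eq:mom} and \eqref{eq:approx}, $\|v_s^g(x)/m-Z_s^{\beta_+}\nu(x)\|_2\to0$. Together with \eqref{eq:neg}, this shows that $v_s^f(x)\ge v_s^g(x)\to+\infty$ in probability. So $b_s(x)\to\beta_+$ in probability, and \eqref{eq:stab} applies.
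\end{proof}

\begin{lem}\label{l:force}
Fix $t\ge1$, a ball $\cB$, and $\eps,K>0$. There is $p_0>0$ such that $\PP([v_t^f]_0\ge KA)\ge p_0$ whenever $A\ge1$,
\[
\int\e^{-|y|}|f(y)|\,\dif y\le A/\eps,\qquad\text{and}\qquad \int_0^1\!\!\int_{\cB}\big(1+(G_sf)^+\big)\ge\eps A .
\]
\end{lem}

\begin{proof}
Choose a nonnegative $h\in C_c(\R^d)$ with $\phi*h\ge\one_{\cB}$. Let $\mathcal D$ be the Girsanov density that gives $W$ the drift $\tau h$ during $[0,1]$, where $\tau>0$. Under the new measure, \eqref{eq:spde} acquires the drift $\tau(\phi*h)\sigma(v)\ge0$, so $\E[\mathcal Dv_s]\ge G_sf$. Since $\sigma(z)\ge c(1+z^+)$, Jensen's inequality gives $\E[\mathcal D\sigma(v_s)]\ge c(1+(G_sf)^+)$. Duhamel's formula now yields $\E[\mathcal D[v_t]_0]\ge(c\tau\eps-C/\eps)A$. Choose $\tau$ so that this is at least $2KA$. Then
\[
KA\le\|\mathcal D\|_4\,\|[v_t]_0\|_4\,\PP([v_t]_0\ge KA)^{1/2},
\]
and $\|[v_t]_0\|_4\le C_\eps A$ by \eqref{eq:dec}.
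\end{proof}

\section{Construction of the stationary solution}\label{s:stat}

In this section we prove Theorem~\ref{t:stat}. We start from the following consequence of strong noise, which is proved in Appendix~\ref{s:app}.

\begin{prop}\label{p:entropy}
If $\beta>\beta_{\mathrm c}$, then $m_\beta(t)/\log t\to\infty$ as $t\to\infty$.
\end{prop}

\subsection{Contraction of fractional moments}
The use of fractional moments of cube masses follows Comets and Vargas \cite{CV}.

\begin{lem}\label{l:T}
For all large $T$, and all $\mu,\nu\in\cP$, we have $\E\sum_k[Z_T^{\beta_+}\mu]_k\log[Z_T^{\beta_+}\nu]_k\ge10$.
\end{lem}

\begin{proof}
The expression is linear in $\mu$ and concave in $\nu$, so we may take $\mu=\delta_y$ and $\nu=\delta_{y'}$. Call the two families of cube masses $\zeta_k$ and $\zeta'_k$, and write $Z=Z^{\beta_+}$. The log-sum inequality, applied to the Chapman--Kolmogorov equation at time $1$, gives
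\[
\E\sum_k\zeta_k\log\frac{\zeta_k}{\zeta_k'}\le\E\int Z_1(y,z)\log\frac{Z_1(y,z)}{Z_1(y',z)}\,\dif z\le C,
\]
with $C$ independent of $T$. The sum $M=\sum_k\zeta_k$ has the law of $u_T^{\beta_+}(0)$. With $p_k=\E\zeta_k$, we have $\sum_k\zeta_k\log(\zeta_k/(Mp_k))\ge0$. Hence
\[
\E\sum_k\zeta_k\log\zeta_k\ge m_{\beta_+}(T)+\sum_kp_k\log p_k\ge m_{\beta_+}(T)-\tfrac d2\log T-C .
\]
Now apply Proposition~\ref{p:entropy}.
\end{proof}

We fix such a $T\ge1$ for the rest of the paper. Every family $\zeta_k=[Z_T^b\mu]_k$ with $\mu\in\cP$ satisfies
\begin{equation}\label{eq:zeta}
\sum_k\E\zeta_k=1,\qquad\|\zeta_k\|_p\le C\e^{-c|k|^2}.
\end{equation}
We can therefore fix $\eta\in(0,\frac14]$ such that $x_k=\eta\log\zeta_k$ satisfies $\sum_k\E[\zeta_kx_k^2\e^{|x_k|}]\le\eta$ for all these families. Put $\theta=1-\eta$. Call the family \emph{expanding} if $\sum_k\E[\zeta_k\log\zeta_k]\ge5$. In that case
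\begin{equation}\label{eq:expand}
\sum_k\E\big[\zeta_k(x_k-x_k^2\e^{|x_k|})\big]\ge4\eta,\qquad\text{and so}\qquad\sum_k\E\zeta_k^\theta\le1-4\eta .
\end{equation}

For $\mu\in\cP$ and a probability measure $\nu_j$ on $Q_j$, define
\[
\Xi^b=\sum_k\e^{\delta|k|}[Z_T^b\mu]_k,\qquad F_j=\sum_k\e^{\delta|k-j|}[Z_T^{\beta_+}\nu_j]_k^\theta .
\]
Fix $\delta\in(0,\frac12)$ so small that always $\E\Xi^b\le1+\eta$ and $\E F_j\le1-3\eta$. We claim that there is $j_0$ such that, uniformly in $b,\mu,\nu_j$,
\begin{equation}\label{eq:decor}
\E[\Xi^bF_j]\le1-\tfrac32\eta+C\one_{|j|\le j_0}.
\end{equation}
Indeed, $\Xi^b-\E\Xi^b$ is an It\^o integral against $W$. By \eqref{eq:mom}, its part outside the ball of radius $|j|/2$ about $0$ is uniformly $o(1)$ in $L^2$ as $|j|\to\infty$. The variables $F_0$, for $\nu_0\in\cP$, form a compact subset of $L^2$. By martingale convergence, $F_j$ is thus uniformly within $o(1)$ of its conditional expectation given $W$ in the ball of radius $|j|/2$ about $j$. After centering, that conditional expectation is an It\^o integral over this ball. Integrals over disjoint sets are orthogonal, so $\Cov(\Xi^b,F_j)\to0$, and \eqref{eq:decor} follows.

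Define
\[
\Sigma_\pm(f)=\sum_k\e^{-\delta|k|}[f^\pm]_k^\theta,\qquad\Sigma=\Sigma_++\Sigma_- ,
\]
and note that $\int\e^{-|y|}f^\pm(y)\,\dif y\le C\Sigma_\pm(f)^{1/\theta}$.

\begin{lem}\label{l:contr}
There are $C_1\ge1$ and a centered ball $\cB\supset Q$ such that, for all $f$, $b$ and $\mu\in\cP$,
\begin{align}
\E\Sigma_\pm(v_T^f)&\le(1-\eta)\Sigma_\pm(f)+C_1,\label{eq:contr1}\\
\E[\Xi^b\Sigma_\pm(v_T^f)]&\le(1-\eta)\Sigma_\pm(f)+C\Big(1+\int_\cB|f|\Big)^\theta.\label{eq:contr2}
\end{align}
Moreover, $\|\Sigma_\pm(v_T^f)\|_2\le C(1+\Sigma_\pm(f))$.
\end{lem}

\begin{proof}
Write $f^+=\sum_j[f^+]_j\nu_j$. Using $v^f\le v^{f^+}$, \eqref{eq:approx}, and the subadditivity of $z^\theta$, we get
\[
\Sigma_+(v_T^f)\le\sum_j\e^{-\delta|j|}[f^+]_j^\theta F_j+\mathcal E,\qquad\|\mathcal E\|_2\le C\eps^\theta\Sigma_+(f)+C_\eps .
\]
Take $\eps$ small, and use $\E F_j\le1-3\eta$, \eqref{eq:decor}, and $\|F_j\|_2\le C$.
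\end{proof}

\subsection{Escape of tagged mass}
Lemma~\ref{l:contr} gives tightness. It does not control the difference of two solutions, since $\sigma'$ may vanish at the typical values of $v$. We therefore follow a piece of the mass of an infinitesimal perturbation, and show that it is carried off to infinity by a peak of $v$. This is a nonlinear version of the size-biasing used for polymers in \cite{Bir}.

Consider the following Markov chain on pairs $(f,\mu)$, where $f$ is tempered and locally $C^{1/4}$, and $\mu\in\cP$. Let $b=\sigma'(v^f)$ and $\zeta_k=[Z_T^b\mu]_k$. Sample the noise together with an index $k$ according to
\[
\E^*[Y_k]:=\E\sum_k\zeta_kY_k .
\]
The next state is $\big(v_T^f(k+\cdot),\ \zeta_k^{-1}(Z_T^b\mu)(k+\cdot)\one_Q\big)$. Let $\cQ$ be the transition operator. If $F\ge0$ depends only on the first coordinate, then the Markov property and the linearity of $Z^b$ give
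\begin{equation}\label{eq:spine}
\cQ^nF(f,\mu)=\E\sum_k[Z_{nT}^b\mu]_k\,F\big(v_{nT}^f(k+\cdot)\big).
\end{equation}

\begin{prop}\label{p:escape}
There are $\varrho<1$ and a function $\cW(f)$ such that $\cQ\cW\le\varrho\cW$ and
\[
\frac{c}{1+[f]_0^2}\le\cW(f)\le1+\Sigma(f)+\|f\|_{C^{1/4}(2\cB)}^\theta .
\]
\end{prop}

\begin{proof}
We measure the size of $f$, and the dominance of one sign near the origin, by
\[
\cV(f)=1+\Sigma(f)+\eps_1\|f\|^\theta_{C^{1/4}(2\cB)},\qquad\cR(f)=\min_\pm\frac{C_1+\Sigma_\mp(f)}{[f^\pm]_0^\theta}.
\]
We have $\Sigma_\pm(g(k+\cdot))\le\e^{\delta|k|}\Sigma_\pm(g)$. So \eqref{eq:contr2}, \eqref{eq:hol} and \eqref{eq:zeta} give, for a small fixed $\eps_1$,
\begin{equation}\label{eq:QV}
\cQ\cV\le(1-\eta/2)\cV+C_2\Big(1+\int_\cB|f|\Big)^\theta\le C\cV .
\end{equation}

\emph{Step 1: a dominant peak becomes more dominant.} We claim that, for small $\eps_0$ and $\gamma$, the function $\cH=(1\wedge(\cR/\eps_0))^\gamma$ satisfies
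\begin{equation}\label{eq:step1}
\cQ\cH\le(1-\gamma)\cH\qquad\text{on }\{\cR\le\eps_0\}.
\end{equation}
By symmetry, suppose $\cR(f)=D/m^\theta$, where $D=C_1+\Sigma_-(f)$ and $f^+\one_Q=m\nu$ with $\nu\in\cP$. Then $Q$ is $c\cR(f)^{-1/\theta}$-high, so Lemma~\ref{l:lin} applies as $\cR(f)\to0$. By \eqref{eq:dec},
\[
[v_T^f]_k\ge m\xi_k-e_k,\qquad\xi_k=[Z_T^a\nu]_k,\qquad e_k=\big[Z_T^af^-+|r_T|\big]_k,
\]
and $\|e_k\|_4\le C\e^{|k|}D^{1/\theta}$. Separating the cases $2e_k\le m\xi_k$ and $2e_k>m\xi_k$, we find that $1\wedge\cR(v_T^f(k+\cdot))\le\cR(f)Y_k$, where
\[
Y_k=(2/\xi_k)^\theta(1+\Pi_k),\qquad\Pi_k=\frac{\e^{\delta|k|}(C_1+\Sigma_-(v_T^f))+e_k^\theta\one\{2e_k>m\xi_k\}}{D}.
\]
Thus $\cQ\cH\le\cH\,\E^*Y_k^\gamma$.

Let $\cR(f)\to0$. By Lemmas~\ref{l:lin} and~\ref{l:T}, $\E^*\log\xi_k\ge10-o(1)$; the required uniform integrability comes from Lemma~\ref{l:neg} and \eqref{eq:zeta}. Also $\|\Xi^b-\Xi^{\beta_+}\|_2\to0$. Since $\Xi^{\beta_+}$ is an increasing functional and $\Sigma_-(v_T^f)$ is a decreasing one, association and Lemma~\ref{l:contr} give
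\[
\E\big[\Xi^b(C_1+\Sigma_-(v_T^f))\big]\le(1+\eta)(C_1+D)+o(D)\le3D .
\]
For each $k$, $\PP(2e_k>m\xi_k)\to0$ by Lemma~\ref{l:neg}. So the second term of $\Pi_k$ contributes $o(1)$, and $\E^*\Pi_k\le4$. For small $\eps_0$ we conclude that
\[
\E^*\log Y_k\le\log2-9\theta+\log5\le-2 .
\]
By Lemma~\ref{l:neg}, \eqref{eq:zeta} and $\E^*\Pi_k\le4$, we have $\E^*\e^{\gamma_0|\log Y_k|}\le C$ for some $\gamma_0>0$. Hence $\E^*Y_k^\gamma\le1-2\gamma+C\gamma^2$ for small $\gamma$, which proves \eqref{eq:step1}.

\emph{Step 2: either the size contracts or a peak can form.} We claim that, for some $p_1>0$, every state satisfies
\begin{equation}\label{eq:step2}
\cQ\cV\le(1-\eta/4)\cV\qquad\text{or}\qquad\cQ\cH\le1-p_1 .
\end{equation}
Put $A=\cV(f)^{1/\theta}$. If the first alternative fails, then \eqref{eq:QV} gives $1+\int_\cB|f|\ge cA$. The H\"older term in $\cV$ ensures that $\sup_\cB|G_sf-f|\le Cs^{1/8}A$ for $s\le1$. Therefore $\int_0^1\int_\cB(1+|G_sf|)\ge c'A$. By symmetry, we may assume that this holds with $(G_sf)^+$ in place of $|G_sf|$, and $c'/2$ in place of $c'$.

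For any $K$, Lemma~\ref{l:force} gives $\PP([v_T^f]_0\ge KA)\ge p_0(K)$. By \eqref{eq:contr1}, the event $\{C_1+\Sigma_-(v_T^f)\le CA^\theta\}$ has probability at least $\frac12$. Both events are increasing, so their intersection $E$ has probability at least $p_0/2$. For a large fixed $K$ we have $\cR(v_T^f)\le\eps_0/2$ on $E$. By the Cauchy--Schwarz inequality and Lemma~\ref{l:neg},
\[
\E[\zeta_0\one_E]\ge\PP(E)^2/\E\zeta_0^{-1}\ge c .
\]
This gives the second alternative, with $p_1=c(1-2^{-\gamma})$.

\emph{Step 3.} Let $\cW=\cV^\omega\cH^{1-\omega}$, where $\omega\in(0,1)$. H\"older's inequality gives $\cQ\cW\le(\cQ\cV)^\omega(\cQ\cH)^{1-\omega}$. If $\cH=1$ and the first alternative of \eqref{eq:step2} holds, this is at most $(1-\eta/4)^\omega\cW$. In all other cases it is at most $C^\omega(1-\gamma\wedge p_1)^{1-\omega}\cW$. Both factors are less than $1$ when $\omega$ is small.

Clearly $\cH\le\cW\le\cV$. If $\cH<1$, then in the notation of Step 1 we have $m\ge1$, $|[f]_0|\ge m/2$ and $\cH\ge1/m$. This gives the lower bound on $\cW$.
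\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stat}]
Let $\bar f(x)=K\e^{\lambda|x|}$, with $K\ge1$ and $\lambda\le\delta/2$. Put $X_\tau=[v_{nT}^{\tau\bar f}]_0$ for $|\tau|\le1$. Split $\bar f$ over the cubes $Q_j$. For $|j|\le nT$ use \eqref{eq:spine} and Proposition~\ref{p:escape}, and for the other $j$ use $\E Z^b_{nT}=G_{nT}$. With $b=\sigma'(v^{\tau\bar f})$ and $\lambda$ small, this gives
\[
\frac{\dif}{\dif\tau}\E\arctan X_\tau=\E\frac{[Z^b_{nT}\bar f]_0}{1+X_\tau^2}\le CK^2\Big(\varrho^n\sum_{|j|\le nT}\e^{2\lambda|j|}+\sum_{|j|>nT}\e^{(\lambda-1/4)|j|}\Big)\le CK^2\e^{-cn}.
\]
For $x\ge y$ we have $x-y\le(1+|x|+|y|)^2(\arctan x-\arctan y)$. By \eqref{eq:contr1}, $\E|X_{\pm1}|^{2/3}\le CK^{2/3}$. H\"older's inequality therefore shows that $w=v^{\bar f}-v^{-\bar f}\ge0$ satisfies $\E[w_{nT}]_0^{1/4}\le CK\e^{-cn}$, with a new $c$. By translation and comparison, $\E[w_{nT}]_k^{1/4}\le CK\e^{\lambda|k|-cn}$.

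If $|f|,|g|\le\bar f$, then $|v^f-v^g|\le w$. Apply \eqref{eq:hol} to $v^f-v^g$ on $[nT,t]$, where $t-nT\in[1,T+1]$. The result is
\begin{equation}\label{eq:two}
\E\sup_Q|v_t^f-v_t^g|^{1/4}\le C(1+\|f\|_{(\lambda)}+\|g\|_{(\lambda)})\e^{-ct},\qquad t\ge1 .
\end{equation}
Next, \eqref{eq:contr1}, \eqref{eq:hol} and translation invariance give
\begin{equation}\label{eq:tight}
\sup_{t\ge1}\E\|v_t^0\|_{(\lambda')}^\theta<\infty\qquad\text{for all }\lambda'>0 .
\end{equation}
Let $v^{(S)}$ start from $0$ at time $-S$. For $S'\ge S+1$ and $t+S\ge1$, condition on $\F_{-S}$ and use \eqref{eq:two} and \eqref{eq:tight} to get
\[
\E\sup_{Q_k}|v_t^{(S')}-v_t^{(S)}|^{1/8}\le C\e^{-c(t+S)/2}\qquad\text{for all }k .
\]
So $v_t^{(S)}$ converges in probability, in every norm $\|\cdot\|_{(\lambda')}$, to a limit $\tilde v_t$. The limit is adapted, space-time stationary and associated, and it satisfies the bound \eqref{eq:tight}. By continuity in the initial condition, $(\tilde v_t)_{t\ge s}$ is the solution started from $\tilde v_s$. Taking $g=\tilde v_0$ in \eqref{eq:two} and using Jensen's inequality gives \eqref{eq:sync}.
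\end{proof}

\section{The flux to infinity}\label{s:flux}

In this section we prove an upper bound of the right order on the tails, and show that $J>0$. Given $f$, take $a$ as in \eqref{eq:dec}, write $f^+=\sum_j[f^+]_j\nu_j$, and set $\zeta_{jk}=[Z_T^a\nu_j]_k$. By Lemmas~\ref{l:lin} and~\ref{l:T}, there is $K_0$ such that $(\zeta_{jk})_k$ is expanding whenever $Q_j$ is $K_0$-high. Throughout the section, $X_j=[\tilde v_0^+]_j$.

\begin{prop}\label{p:upper}
For each $\lambda'>0$ and all $s>0$,
\[
\PP\Big(\sup_k\e^{-\lambda'|k|}\|\tilde v_0\|_{C^{1/4}(Q_k)}>s\Big)\le C_{\lambda'}/s .
\]
\end{prop}

\begin{proof}
Take $f=\tilde v_0^+$. By comparison, $[\tilde v_T^+]_0\le\sum_jX_j\zeta_{j0}+[|r_T|]_0$. For $s\ge K_0$ let $g(z)=z^\eta/(s^\eta+z^\eta)$ and $\psi(z)=z(1-g(z))$. Then $\psi$ is increasing and subadditive, and $\psi(z)\le z\wedge s^\eta z^\theta$. In particular $\E\psi(X_0)<\infty$. Stationarity in time and space gives
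\[
\E\psi(X_0)\le\E\sum_k\psi(X_0\zeta_{0k})+C .
\]
Since $g$ is the logistic function of $\eta\log(z/s)$, Taylor's formula gives
\[
g(z\zeta)\ge g(z)+g(z)(1-g(z))(x-x^2\e^{|x|}),\qquad x=\eta\log\zeta .
\]
On $\{X_0\ge K_0\}$ we apply \eqref{eq:expand} conditionally on $\F_0$. The complementary event contributes at most $K_0$. Hence
\[
4\eta\,\E\big[X_0\,g(X_0)(1-g(X_0));X_0\ge K_0\big]\le K_0+C .
\]
As $zg(z)(1-g(z))\ge s/4$ for $z\ge s$, we get $\PP(X_0>s)\le C/s$. The same holds for $[\tilde v_0^-]_0$.

By a union bound, $A=1+\int\e^{-4|y|}|\tilde v_0(y)|\,\dif y$ also has tail at most $C/s$. Then \eqref{eq:hol} gives $\PP(\|\tilde v_1\|_{C^{1/4}(Q)}>s)\le C\E[1\wedge(A/s)^2]\le C/s$. One more union bound finishes the proof.
\end{proof}

For $t>0$ and $s\ge0$, the net amount of mass that crosses level $s$ in time $t$ is
\[
D_{t,s}(f)=\E(v_t^f(0)-s)^+-G_t(f-s)^+(0).
\]
This is Lipschitz in $f$ for the norm $\|f\|:=\|f\|_{(1)}$, uniformly in $s$. Let $\iota(f)=G_tf^+(0)\wedge G_tf^-(0)$. For fixed $t$,
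\begin{equation}\label{eq:D}
-\iota(f)\le D_{t,0}(f)\le C,\qquad|D_{t,s}-D_{t,0}|\le s,\qquad|D_{t,s}(f)|\le C(1+\|f\|^2)/s .
\end{equation}
The first bound uses $\E v_t^f=G_tf$ and \eqref{eq:dec}. The second uses $z^+-(z-s)^+=z^+\wedge s$, and the third uses $(z-s)^+\le z^2/s$.

\begin{prop}\label{p:flux}
The limit $J$ of Theorem~\ref{t:tails} exists and is positive, and $\E D_{t,s}(\tilde v_0)=Jt$ for all $t>0$ and $s\ge0$.
\end{prop}

\begin{proof}
By association and \eqref{eq:tight}, $\PP(\iota(v_\tau^0)>r)\le Cr^{-2\theta}$, uniformly in $\tau\ge1$. So $D_{t,0}(v_\tau^0)$ is uniformly integrable, and
\[
\E v^0_{\tau+t}(0)^+-\E v^0_\tau(0)^+=\E D_{t,0}(v_\tau^0)\xrightarrow[\tau\to\infty]{}\E D_{t,0}(\tilde v_0).
\]
Since $\E v_\tau^0(0)=0$, it follows that $J$ exists and that the right side equals $Jt$. By stationarity, applied to the bounded function $z^+\wedge s$, we have $\E D_{t,s}(\tilde v_0)=\E D_{t,0}(\tilde v_0)$.

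To prove $J>0$, take $f=\tilde v_0$ and $K\ge1$. Let $\mathcal G$ be the set of $j$ such that $Q_j$ is $K_0$-high and $X_j\ge K$. Put
\[
X'=[\tilde v_T^+]_0,\qquad\bar X=\sum_{j\in\mathcal G}X_j\zeta_{j0},\qquad e_0=\big[Z_T^af^-+|r_T|\big]_0 ,
\]
so that $X'\ge(\bar X-e_0)^+$. Let $\psi(z)=z\wedge K^\eta z^\theta$. The function $z-\psi(z)$ is nondecreasing and $1$-Lipschitz, so
\[
X'\ge\psi(X')+\bar X-K^\eta\bar X^\theta-\bar X\wedge e_0 .
\]
Condition on $\F_0$, subtract $[G_Tf^+]_0=\sum_jX_j\E[\zeta_{j0}\mid\F_0]$, and then take expectations. The left side becomes $JT$. On the right we use $\E\psi(X')=\E\psi(X_0)$, translation invariance, and \eqref{eq:expand}:
\begin{align*}
JT&\ge\E\psi(X_0)-\E[X_0;0\notin\mathcal G]-(1-4\eta)K^\eta\E[X_0^\theta;X_0\ge K]-\E[\bar X\wedge e_0]\\
&=4\eta K^\eta\E[X_0^\theta;X_0\ge K]-\E[X_0;K\le X_0<K_0(1+N_0)]-\E[\bar X\wedge e_0],
\end{align*}
where $N_0=N_0(f)$. We have $\E[e_0\mid\F_0]\le C(1+N_0)$ and $x\wedge y\le\sqrt{xy}$. So each of the last two terms is at most
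\[
C\sum_j\e^{-|j|}\,\E\big[X_j^{1/2}\one\{X_j\ge K\}(1+N_0)^{1/2}\big]\le C\,\E[X_0^{1/2};X_0\ge K].
\]
Here we used association, since $N_0$ is a decreasing functional. Consequently
\[
JT\ge(4\eta K^\eta-C)\,\E[X_0^\theta;X_0\ge K],
\]
with $C$ independent of $K$. Lemma~\ref{l:force}, applied conditionally on $\tilde v_{-T}$ with $A=1$, shows that $\PP(X_0\ge K)>0$ for every $K$. Taking $K$ large gives $J>0$.
\end{proof}

\section{Universality of the tails}\label{s:tail}

In this section we prove Theorem~\ref{t:tails}. Limit points of the rescaled law of $\tilde v_0$ yield infinite invariant measures for the linear equation, which we identify by a martingale argument. Write $\beta=\beta_+$ and $Z=Z^\beta$.

\subsection{The size-biased linear equation}
For a compactly supported probability measure $\nu$, let
\begin{equation}\label{eq:sb}
g_t=Z_t\nu,\qquad M_t=\int g_t,\qquad\rho_t=g_t/M_t,\qquad\hat\PP=M_t\PP\ \text{ on }\F_t .
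\end{equation}
Put $\Upsilon_t=\sum_k[\rho_t]_k^\theta\ge1$ and $\vartheta=\sqrt\theta$.

\begin{lem}\label{l:mart}
We have $\sup_{t\ge1}\hat\E\Upsilon_t<\infty$. Suppose that $(H_t)_{t\ge1}$ is a $\PP$-martingale with $\dif H_t=\beta\la p_t,\dif U_t\ra$, and that
\[
|H_t|\le CM_t\Upsilon_t^{1/4},\qquad[|p_t|]_k\le CM_t\Upsilon_t^{1/4}[\rho_t]_k^\vartheta .
\]
Let $q_t=(p_t-H_t\rho_t)/M_t$. Then $\|\phi*q_t\|_{L^1}\to0$ in $\hat\PP$-probability along a sequence $t\to\infty$.
\end{lem}

\begin{proof}
For $g\ge0$ let $\mathcal U(g)=(\int g)^\eta\sum_k[g]_k^\theta$, so that $\hat\E\Upsilon_t=\E\,\mathcal U(g_t)$. Write $g=\sum_j[g]_j\nu_j$. By H\"older's inequality and \eqref{eq:decor},
\begin{align*}
\E\,\mathcal U(Z_Tg)&\le\sum_j[g]_j^\theta(\E F_j)^\theta\Big(\E\Big[F_j\int Z_Tg\Big]\Big)^\eta\\
&\le(1-3\eta)^\theta\sum_j[g]_j^\theta\Big(\int g+C\sum_{|i-j|\le j_0}[g]_i\Big)^\eta\le(1-3\eta)^\theta\,\mathcal U(g)+C\int g .
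\end{align*}
Iterating from a time in $[1,T+1]$ gives the first claim.

Under $\hat\PP$, the ratio $H_t/M_t$ is therefore an $L^2$-bounded martingale. Its quadratic variation is $\beta^2\int\|q_t\|_R^2\,\dif t$. So $\hat\E\|q_t\|_R^2\to0$ along a sequence. The numbers $a_k=[|\phi*q_t|]_k$ satisfy $a_k\le\|q_t\|_R$. Since $\phi$ has compact support, they also satisfy $\sum_ka_k^\vartheta\le C\Upsilon_t^{5/4}$. Hence $\sum_ka_k\le C\|q_t\|_R^{1-\vartheta}\Upsilon_t^{5/4}$.
\end{proof}

\begin{lem}\label{l:forget}
Let $\Theta\ge0$ be a random continuous function, independent of the noise, with $\E\Theta\equiv1$. For every compactly supported finite signed measure $\mu$, we have $\E\la Z_t\Theta,\mu\ra^+\to\ell_\beta(\mu)$.
\end{lem}

\begin{proof}
Let $w_t=Z_t\mu$. By time reversal and Jensen's inequality,
\[
\E\la u_t^\beta,\mu\ra^+=\E\Big(\int w_t\Big)^+\le\E\la Z_t\Theta,\mu\ra^+\le\E\int w_t^+ .
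\]
So it suffices to prove that $\E\|w_t\|_{L^1}-\E|\int w_t|\to0$. The first term is nonincreasing and the second is nondecreasing, so a subsequence is enough.

Normalize $\nu=|\mu|$ to be a probability measure, and let $\bar\phi=\phi/\int\phi$. Apply Lemma~\ref{l:mart} with $H_t=\int w_t$ and $p_t=w_t$. Since $|q_t|\le2\rho_t$, we get $\E\|\bar\phi*w_t\|_{L^1}-\E|\int w_t|\to0$ along a sequence. This finishes the proof when $\phi=\delta_0$. Otherwise $\bar\phi\le CG_1$, and for deterministic $w\in L^1$,
\begin{align*}
\|w\|_{L^1}-\|\bar\phi*w\|_{L^1}&\le C\int G_1w^+\wedge G_1w^-\\
&\le C\,\E\int Z_1w^+\wedge Z_1w^-\le C\big(\|w\|_{L^1}-\E\|Z_1w\|_{L^1}\big).
\end{align*}
The middle step uses \eqref{eq:neg} and $\E[X\wedge Y]\ge(\E X^{-1}+\E Y^{-1})^{-1}$. For $w=w_t$ the expectation of the right side tends to zero, because $\E\|w_t\|_{L^1}$ converges.
\end{proof}

\subsection{The tail measure}
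\begin{proof}[Proof of Theorem~\ref{t:tails}]
\emph{Step 1: limit points.} Let $\mathcal C$ be the Banach space of continuous $f$ with $f(x)=o(\e^{|x|})$, with norm $\|f\|=\|f\|_{(1)}$. Let $\Lambda_s=s\,\PP(\tilde v_0/s\in\cdot)$. By Proposition~\ref{p:upper} and the Arzel\`a--Ascoli theorem, these measures are bounded and tight outside each neighborhood of $0$. So every sequence $s\to\infty$ has a subsequence along which $\Lambda_s$ converges to a measure $\Lambda$ on $\mathcal C\setminus\{0\}$, when tested against bounded continuous functions vanishing near $0$ (see \cite{HL}).

The limit is translation invariant, and $\Lambda(\|f\|>r)\le C/r$. By association,
\[
\Lambda_s(f(x)>\eps,\ f(y)<-\eps)\le C/(\eps^2s).
\]
Hence $\Lambda=\Lambda_++\Lambda_-$, where $\Lambda_\pm$ is carried by $\{\pm f\ge0\}$.

Suppose that functions $F_s$ on $\mathcal C$ are uniformly bounded and uniformly Lipschitz, that $|F_s(f)|\le C(\|f\|^2+s^{-2})$, and that $F_s\to F$ at every $f$ of constant sign. Then
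\begin{equation}\label{eq:pass}
\int F_s\,\dif\Lambda_s\to\int F\,\dif\Lambda,
\end{equation}
because the set $\{\|f\|\le\eps\}$ contributes at most $C(\eps+1/s)$.

Let $\chi\in C_c^\infty(\R^n\setminus\{0\})$, and take $F_s(f)=\E\chi\big((v_t^{sf}(x_i)^+/s)_{i\le n}\big)$. Stationarity of $\tilde v$, \eqref{eq:approx} and \eqref{eq:pass} give
\[
\int\chi\big((f(x_i))_i\big)\,\Lambda_+(\dif f)=\int\E\chi\big((Z_tf(x_i))_i\big)\,\Lambda_+(\dif f).
\]
So $\Lambda_+$ is invariant for the linear equation.

Next take $F_s(f)=D_{t,s}(sf)/s$, truncated at $\pm3$. By association and Proposition~\ref{p:upper}, $\iota(\tilde v_0)$ is integrable. So by \eqref{eq:D} the truncation changes $\int F_s\,\dif\Lambda_s$ by $o(1)$. Proposition~\ref{p:flux} and \eqref{eq:pass} yield
\begin{equation}\label{eq:fluxlim}
Jt=\int\big\{\E(Z_tf(0)-1)^+-G_t(f-1)^+(0)\big\}\,\Lambda_+(\dif f).
\end{equation}
In particular, $\Lambda_+\neq0$.

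\emph{Step 2: homogeneity.} With $\chi$ and $x_i$ as above, let $g_t^i=Z_t\delta_{x_i}$, and use \eqref{eq:sb} with $\nu=\frac1n\sum_i\delta_{x_i}$. Put $z_t(f)=(\la f,g_t^i\ra)_{i\le n}$ and
\[
H_t^\chi=\int\chi(z_t(f))\,\Lambda_+(\dif f),\qquad p_t(y)=\sum_ig_t^i(y)\int\partial_i\chi(z_t(f))f(y)\,\Lambda_+(\dif f).
\]
By invariance and time reversal, $H^\chi$ is a martingale. We check the hypotheses of Lemma~\ref{l:mart}.

Let $\alpha=1-\eta/5$. The functions $(\sup_{Q_k}f)^\alpha$ are bounded in the normable space $L^{1/\alpha,\infty}(\Lambda_+)$. The triangle inequality there, followed by Jensen's inequality, gives
\[
\Lambda_+(\la f,g_t\ra>r)\le\frac Cr\Big(\sum_k[g_t]_k^\alpha\Big)^{1/\alpha}\le\frac CrM_t\Upsilon_t^{1/4}.
\]
If $f\ge0$ and $z_t(f)\in\operatorname{supp}\chi$, then $c\le\la f,g_t\ra\le C$. So $|H_t^\chi|\le CM_t\Upsilon_t^{1/4}$, which also shows that $H_t^\chi\in L^2(\PP)$. Moreover,
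\[
[|p_t|]_k\le C\int_0^C\big(M_t\Upsilon_t^{1/4}\big)\wedge\frac{[g_t]_k}r\,\dif r\le CM_t\Upsilon_t^{1/4}[\rho_t]_k^\vartheta .
\]
To identify the integrand of $H^\chi$, let $h\in C_c^\infty(\R^d)$ and $1\le t<t'$. By Girsanov's theorem, $\E[H^\chi_{t'}\int_t^{t'}\la h,\dif W\ra\mid\F_t]$ is the derivative at $\tau=0$ of $\E[H^\chi_{t'}\mid\F_t]$ when the potential $\tau\beta\,\phi*h$ is added during $[t,t']$. This potential is bounded, so the estimates above allow differentiation under the integrals. By Duhamel's formula and the invariance of $\Lambda_+$, the derivative equals $\beta\int_t^{t'}\E[\la p_r,\phi*h\ra\mid\F_t]\,\dif r$. Hence $\dif H^\chi_t=\beta\la p_t,\dif U_t\ra$.

Let $\tilde\chi(z)=z\cdot\nabla\chi(z)-\chi(z)$. Then $\int q_t=H_t^{\tilde\chi}/M_t$. This is bounded in $L^4(\hat\PP)$, and its $\hat\PP$-mean is $H_0^{\tilde\chi}$. By Lemma~\ref{l:mart} it tends to zero in probability along a sequence. Therefore $H_0^{\tilde\chi}=0$. Applying this to the dilates of $\chi$, we see that $r^{-1}\int\chi((rf(x_i))_i)\,\Lambda_+(\dif f)$ does not depend on $r>0$. Thus $\Lambda_+$ is homogeneous of degree $-1$. In polar coordinates,
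\begin{equation}\label{eq:polar}
\Lambda_+=c'\int_0^\infty\PP(r\Theta\in\cdot)\,\frac{\dif r}{r^2},
\end{equation}
where $c'>0$, $\Theta\ge0$, and $\|\Theta\|$ is deterministic. By translation invariance we may normalize so that $\E\Theta\equiv1$. We take $\Theta$ independent of the noise.

\emph{Step 3: the constant.} Let $\Phi(z)=z\log z$. Uniformly in $z\ge0$,
\[
\int_0^A(rz-1)^+\,\frac{\dif r}{r^2}=\Phi(z)+z(\log A-1)+O(1/A).
\]
Insert \eqref{eq:polar} into \eqref{eq:fluxlim}. The terms linear in $z$ cancel, leaving
\[
Jt/c'=\E\Phi(Z_t\Theta(0))-\E\,G_t\Phi(\Theta)(0).
\]
Jensen's inequality gives $\E\Phi(Z_t\Theta(0))\ge m_\beta(t)$. It also gives
\[
\Phi(Z_t\Theta)\le(Z_t\Theta)\log u_t^\beta+Z_t\Phi(\Theta).
\]
Since $\Theta(y)\le C\e^{|y|}$, we have $\E\Phi(\Theta(y))\le C+|y|$. Combining these bounds,
\[
m_\beta(t)-C(1+\sqrt t)\le Jt/c'\le m_\beta(t).
\]
So $\kappa(\beta_+)$ exists and equals $J/c'\in(0,\infty)$. That is, $c'=c_+$.

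Finally, by \eqref{eq:polar} and invariance,
\[
\Lambda_+(\la f,\mu\ra>1)=c_+\E\la\Theta,\mu\ra^+=c_+\E\la Z_t\Theta,\mu\ra^+\qquad\text{for all }t .
\]
By Lemma~\ref{l:forget}, this equals $c_+\ell_{\beta_+}(\mu)$. Symmetrically, $\Lambda_-(\la f,\mu\ra>1)=c_-\ell_{\beta_-}(-\mu)$. Homogeneity gives $\Lambda(\la f,\mu\ra=1)=0$. Since these values do not depend on the subsequence, \eqref{eq:tails} follows.
\end{proof}

\section{Convergence to stable white noise}\label{s:white}

In this section we prove Theorem~\ref{t:white}. Let $Y^s(x)=(-s)\vee\tilde v_0(x)\wedge s$. By Proposition~\ref{p:upper}, $\Var Y^s(0)\le Cs$. The next lemma says that the correlation length of $Y^s$ stays bounded as $s\to\infty$.

\begin{lem}\label{l:cov}
For $s\ge1$ and $x\in\R^d$, we have $0\le\Cov(Y^s(0),Y^s(x))\le Cs\,\e^{-c|x|}$.
\end{lem}

\begin{proof}
The lower bound is association. Let $n=\lfloor\eps|x|\rfloor$, $t=nT+1$ and $f=\tilde v_{-t}$, where $\eps$ is small. Then
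\begin{equation}\label{eq:covsplit}
\Cov(Y^s(0),Y^s(x))\le\E\Cov(Y^s(0),Y^s(x)\mid\F_{-t})+\Var\E[Y^s(0)\mid\F_{-t}].
\end{equation}

For the first term, condition on $f$ and switch off $W$ outside the ball of radius $|x|/2$ about $0$. At points $z$ where this changes $U$, we have
\[
\|\sigma(v^f_r(z))\|_2\le C\e^{Ct-|x|/2}(1+\|f\|)\e^{2|z|},\qquad r\le t .
\]
So the argument for \eqref{eq:mom} shows that $v_t^f(0)$ changes by at most $C\e^{Ct-|x|/2}(1+\|f\|)$ in $L^2$. Do the same around $x$. The two localized variables are conditionally independent. For small $\eps$, the conditional covariance is therefore at most
\[
s^2\wedge C\e^{-|x|/4}A^2,\qquad A=1+\|f\|+\|f(x+\cdot)\| .
\]
Since $\PP(A>r)\le C/r$, its expectation is at most $Cs\,\e^{-|x|/8}$.

We bound the second term of \eqref{eq:covsplit} in two ways. The solution started from $0$ at time $-t$ is independent of $\F_{-t}$, so \eqref{eq:sync} gives the bound $Cs^2\e^{-cn}$. On the other hand, $|Y^s|\le s^\eta|\tilde v_0|^\theta$. So \eqref{eq:dec} and \eqref{eq:contr1} give
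\[
|\E[Y^s(0)\mid\F_{-t}]|\le s\wedge Cs^\eta\big(1+(1-\eta)^n\Sigma(f)\big).
\]
By Proposition~\ref{p:upper}, $\PP(\Sigma(f)>r)\le Cr^{-1/\theta}$. As $1/\theta<2$ and $\eta\le\frac14$, we obtain the bound $Cs^{1/2}+Cs(1-\eta)^{n}$. The lemma follows, because $s^{1/2}\wedge s^2\e^{-cn}\le s\,\e^{-cn/3}$.
\end{proof}

We will use Newman's inequality \cite{New}: associated square-integrable variables $Y_j$ satisfy
\[
\Big|\E\e^{\ii\sum_j\xi_jY_j}-\prod_j\E\e^{\ii\xi_jY_j}\Big|\le\sum_{j\ne k}|\xi_j\xi_k|\Cov(Y_j,Y_k),\qquad\xi_j\in\R .
\]
Stable limits for associated sequences were studied in \cite{DJ}.

\begin{proof}[Proof of Theorem~\ref{t:white}]
Let $N=L^d$ and $\Psi(\xi)=-\frac\pi2(c_++c_-)|\xi|-\ii(c_+-c_-)\xi\log|\xi|$. Tile $\R^d$ by cubes $I$ of side $K$, and put $V_I=\int_I\tilde v_0$. For fixed $K$, Theorem~\ref{t:tails} gives $\PP(\pm V_I>r)\sim c_\pm K^d/r$. By the classical stable limit theorem \cite[\S XVII.5]{Fel}, there are constants $b_{L,K}$ such that
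\begin{equation}\label{eq:block}
NK^{-d}\log\E\e^{\ii\xi V_I/N}-\ii\xi b_{L,K}\xrightarrow[L\to\infty]{}\Psi(\xi),
\end{equation}
locally uniformly in $\xi$. If $\sigma$ is even, then $V_I$ is symmetric and we may take $b_{L,K}=0$. By a diagonal argument, \eqref{eq:block} still holds for some $K=K_L\to\infty$ with $K_L=o(L)$. Set $b_L=b_{L,K_L}$.

Let $\varphi_I$ be the average of $\varphi(\cdot/L)$ over $I$. Only $O(NK^{-d})$ of these are nonzero, and $\sum_I\int_I|\varphi(x/L)-\varphi_I|^2\,\dif x=o(N)$. Fix $A\ge1$ and let $s=AN$. We modify $\E\exp\{\ii N^{-1}\int\varphi(x/L)\tilde v_0(x)\,\dif x\}$ in four steps.
\begin{enumerate}
\item Replace $\tilde v_0$ by $Y^s$. By Proposition~\ref{p:upper}, the error is at most $CN/s=C/A$.
\item Replace $\varphi(\cdot/L)$ by $\varphi_I$ on each $I$. The change in the exponent has mean zero, and by Lemma~\ref{l:cov} its variance is $N^{-2}s\,o(N)=o(1)$.
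\item Factor the expectation over the cubes. By Newman's inequality and Lemma~\ref{l:cov}, the error is at most $CN^{-2}\cdot NK^{-d}\cdot K^{d-1}s=CA/K=o(1)$.
\item In each factor, replace $Y^s$ by $\tilde v_0$. The total error is at most $C/A$.
\end{enumerate}
We arrive at $\prod_I\E\e^{\ii\varphi_IV_I/N}$. Since $K^dN^{-1}\sum_I\varphi_I=\int\varphi$ exactly, \eqref{eq:block} shows that this product equals
\[
\exp\Big\{\ii b_L\int\varphi+\int\Psi(\varphi)+o(1)\Big\}.
\]
Letting $L\to\infty$ and then $A\to\infty$ proves \eqref{eq:white}.

For bounded $f$, summing \eqref{eq:sync} over unit cubes gives $\E\sup_{|x|\le CL}|v_t^f-\tilde v_t|^{1/8}\le C'L^d\e^{-ct}$. This proves the last assertion.
\end{proof}

\section{Space-time white noise}\label{s:BR}

In this section $d=1$ and $R=\delta_0$. We use two known results. Ghosal and Lin \cite{GL} proved that $t^{-1}\log\E u_t^\beta(0)^p\to\beta^4(p^3-p)/24$ for all $p>0$. Also, if $w_0$ is the exponential of $\beta B$ plus a linear function, and is independent of the noise, then $Z_t^\beta w_0/Z_t^\beta w_0(0)$ has the law of $w_0/w_0(0)$ \cite{BG,FQ}. The invariance proved below is a continuum relative of the antishock measures found for the conditioned exclusion process by Belitsky and Sch\"utz \cite{BS}.

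\begin{proof}[Proof of Theorem~\ref{t:BR}]
The functions $p\mapsto t^{-1}\log\E u_t^\beta(0)^p$ are convex, so their derivatives at $p=1$ converge to that of the limit:
\begin{equation}\label{eq:kappa}
m_\beta(t)/t\to\beta^4/12 .
\end{equation}

Let $\Theta(x)=\e^{\beta B(x)-\beta^2|x|/2}$ and $Z=Z^\beta$. By Lemma~\ref{l:forget}, it suffices to show that $\E\la Z_t\Theta,\mu\ra^+=\E\la\Theta,\mu\ra^+$ for every $t$. Put $w_0(x)=\e^{\beta B(x)-\beta^2x/2}$ and $w_t=Z_tw_0$. For $n>0$, let $\PP_n$ have density $1/w_0(-n)$ with respect to $\PP$. Under $\PP_n$, the process $\log w_0$ has independent increments, with drift $\beta^2/2$ on $[-n,0]$ and $-\beta^2/2$ elsewhere. So on $[-n,\infty)$ the function $w_0$ has the law of $\Theta$. For large $n$, the invariance of $w_0$ modulo constants gives
\[
\E\la\Theta,\mu\ra^+=\E\frac{\la w_0,\mu\ra^+}{w_0(-n)}=\E\frac{\la w_t,\mu\ra^+}{w_t(-n)}=\E_n\Big[\frac{w_0(-n)}{w_t(-n)}\cdot\la w_t,\mu\ra^+\Big].
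\]
By \eqref{eq:neg} and \eqref{eq:mom}, both factors on the right are bounded in $L^4(\PP_n)$. Up to errors tending to zero in probability, the first depends only on the noise and the increments of $\log w_0$ within distance $n/3$ of $-n$. Likewise, the second depends only on those within distance $n/3$ of $0$. Hence the two factors converge in law to independent limits, the second being $\la Z_t\Theta,\mu\ra^+$. We conclude that $\E\la\Theta,\mu\ra^+=C_t\,\E\la Z_t\Theta,\mu\ra^+$, with $C_t$ independent of $\mu$. Taking $\mu=\delta_0$ shows that $C_t=1$.
\end{proof}

\appendix
\section{Entropy growth above the phase transition}\label{s:app}

Here we prove Proposition~\ref{p:entropy}. For $R=\delta_0$ it follows from \eqref{eq:kappa}, which used only \cite{GL}. So let $R$ be smooth. We adapt the localization argument of Carmona and Hu \cite{CHu}, and the argument by which Junk and Lacoin \cite{JL} identified strong and very strong disorder on the lattice. A continuum version for polynomially decaying covariances appears in \cite{HXX}, from which we also take the opening observation.

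\begin{proof}[Proof of Proposition~\ref{p:entropy}]
Write $Z=Z^\beta$, and use the notation \eqref{eq:sb} with $\nu\in\cP$, on the canonical space.

\emph{Step 1: localization.} The map $g\mapsto\E\lim_t\int Z_tg$ is a bounded, translation-invariant linear functional on $L^1$. So it is a multiple of $\int g$. By the Markov property at time $1$, $\E M_\infty$ does not depend on $\nu$, and it vanishes because $\beta>\beta_{\mathrm c}$. Hence $M_t\to\infty$ $\hat\PP$-a.s. Under $\hat\PP$, $\log M$ is a Brownian motion with drift $\frac12$, run with the clock $\beta^2\int\|\rho_t\|_R^2\,\dif t$. So this clock diverges $\hat\PP$-a.s.

The operator $\Delta+\beta^2R$ has a principal eigenvalue $E_0>0$, with a bounded, positive, even eigenfunction $h$. For $d\le2$ this holds for every $\beta>0$. For $d\ge3$, failure would mean that $R^{1/2}(-\Delta)^{-1}R^{1/2}$ has norm at most $\beta^{-2}$. The series for the second moment would then show that $u_t^{\beta'}(0)$ is bounded in $L^2$ for all $\beta'<\beta$, contradicting $\beta>\beta_{\mathrm c}$.

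The process $I_t=\la\rho_t,h*\rho_t\ra$ is bounded, and $I_t\ge c\|\rho_t\|_R^2$. By It\^o's formula, its drift under $\hat\PP$ is
\[
E_0I_t-2\beta^2\la\rho_t(h*\rho_t),R*\rho_t\ra+\beta^2I_t\|\rho_t\|_R^2\ \ge\ \big(E_0-2\beta^2\sup R*\rho_t\big)I_t .
\]
Choose $c_0\in(0,1)$ so that this is at least $E_0I_t/2$ whenever $\max_k[\rho_t]_k\le c_0$. Let $\tau$ be the first time after $t_0$ at which this condition fails. Optional stopping gives $\hat\E\int_{t_0}^\tau I_t\,\dif t<\infty$. Since the clock diverges, $\tau<\infty$ a.s. So $\hat\PP$-a.s.\ there are arbitrarily large $t$ with $\max_k[\rho_t]_k>c_0$.

\emph{Step 2: repeated growth.} Fix $A>1$. Say that time $t$ is a \emph{success} if $[g_t]_k>A\vee c_0M_t$ for some $k$. By Step 1 and continuity, $\hat\PP$-a.s.\ some positive rational time is a success. For a finite set of positive times, the $\hat\PP$-probability that it contains a success is lower semicontinuous in $\nu$. Since $\cP$ is compact, there is one finite set, contained in some interval $(0,t_A]$, for which this probability exceeds $\frac12$ for all $\nu$.

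At the first success in this set, keep only the mass in a successful cube. That mass exceeds $A$. Its $\PP$-expectation, counting failure as zero, is at least $c_0/2$. Normalize the retained mass and repeat the procedure $n$ times. This gives
\begin{equation}\label{eq:growth}
\hat\PP\Big(\sup_{t\le nt_A}M_t\ge A^n\Big)\ge(c_0/2)^n\qquad\text{for all }\nu\in\cP .
\end{equation}

\emph{Step 3: detection.} Now take $\nu=\delta_0$. Then $m_\beta(t)$ is the relative entropy of $\hat\PP$ with respect to $\PP$ on $\F_t$; in particular it is nondecreasing. Let $t_n=\lceil(4/c_0)^n\rceil(nt_A+1)$, and divide $[0,t_n]$ into intervals of length $nt_A+1$. For each interval and each $|k|\le t_n$, start the linear equation from $\one_{Q_k}$ one time unit into the interval. Let $E_n$ be the event that one of these solutions reaches total mass $A^n$ within its interval. By Doob's inequality, $\PP(E_n)\le Ct_n^{d+1}A^{-n}$.

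By the Feynman--Kac and Cameron--Martin formulas, $\hat\PP$ is obtained by adding the drift $\beta R(\cdot-X_t)$ to $U$, where $X$ is an independent Brownian motion. Suppose $X$ begins an interval in $Q_k$. One time unit later, its conditional law dominates $c\one_{Q_k}\dif x$. So by \eqref{eq:growth}, given the past, the solution started from $\one_{Q_k}$ reaches mass $A^n$ with probability at least $c(c_0/2)^n$. There are at least $(4/c_0)^n$ intervals, and $\sup_{t\le t_n}|X_t|\le t_n/2$ with probability tending to one. Hence $\hat\PP(E_n)\to1$.

The entropy inequality now gives, for large $n$,
\[
m_\beta(t_n)\ge\tfrac12\big(n\log A-(d+1)\log t_n\big)-C .
\]
Since $\log t_n\sim n\log(4/c_0)$, we obtain
\[
\liminf_{t\to\infty}\frac{m_\beta(t)}{\log t}\ge\frac{\log A}{2\log(4/c_0)}-\frac{d+1}2 .
\]
The constant $c_0$ does not depend on $A$, so we may let $A\to\infty$.
\end{proof}

\begin{thebibliography}{99}
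\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha, and T. Sepp\"al\"ainen, The Green's function of the parabolic Anderson model and the continuum directed polymer, arXiv:2208.11255.
\bibitem{BS} V. Belitsky and G. M. Sch\"utz, Microscopic structure of shocks and antishocks in the ASEP conditioned on low current, \emph{J. Stat. Phys.} 152 (2013).
\bibitem{BG} L. Bertini and G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{Bir} M. Birkner, A condition for weak disorder for directed polymers in random environment, \emph{Electron. Commun. Probab.} 9 (2004).
\bibitem{BR} B. M. Brown and S. I. Resnick, Extreme values of independent stochastic processes, \emph{J. Appl. Probab.} 14 (1977).
\bibitem{CHu} P. Carmona and Y. Hu, Strong disorder implies strong localization for directed polymers in a random environment, \emph{ALEA} 2 (2006).
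\bibitem{CD} L. Chen and R. C. Dalang, Moments and growth indices for the nonlinear stochastic heat equation with rough initial conditions, \emph{Ann. Probab.} 43 (2015).
\bibitem{CE} L. Chen and N. Eisenberg, Invariant measures for the nonlinear stochastic heat equation with no drift term, \emph{J. Theoret. Probab.} 37 (2024).
\bibitem{CHuang} L. Chen and J. Huang, Comparison principle for stochastic heat equation on $\R^d$, \emph{Ann. Probab.} 47 (2019).
\bibitem{CKNP} L. Chen, D. Khoshnevisan, D. Nualart, and F. Pu, Central limit theorems for spatial averages of the stochastic heat equation via Malliavin--Stein's method, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 11 (2023).
\bibitem{CV} F. Comets and V. Vargas, Majorizing multiplicative cascades for directed polymers in random media, \emph{ALEA} 2 (2006).
\bibitem{CFG} J. T. Cox, K. Fleischmann, and A. Greven, Comparison of interacting diffusions and an application to their ergodic theory, \emph{Probab. Theory Related Fields} 105 (1996).
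\bibitem{DJ} A. R. Dabrowski and A. Jakubowski, Stable limits for associated random variables, \emph{Ann. Probab.} 22 (1994).
\bibitem{DM} A. Dunlap and C. Mukherjee, Additive-multiplicative stochastic heat equations, stationary solutions, and Cauchy statistics, \emph{Ann. Appl. Probab.} 35 (2025), 2526--2543.
\bibitem{Fel} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed., Wiley, 1971.
\bibitem{FQ} T. Funaki and J. Quastel, KPZ equation, its renormalization and invariant measures, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 3 (2015).
\bibitem{GL} P. Ghosal and Y. Lin, Lyapunov exponents of the SHE under general initial data, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).
\bibitem{Gol} C. M. Goldie, Implicit renewal theory and tails of solutions of random equations, \emph{Ann. Appl. Probab.} 1 (1991).
\bibitem{GuLi} Y. Gu and J. Li, Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher, \emph{SIAM J. Math. Anal.} 52 (2020).
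\bibitem{HXX} J. Hong, J. Xiong, and W. Xu, A phase transition and critical persistence for superprocesses in random environments, arXiv:2611.36845.
\bibitem{HNV} J. Huang, D. Nualart, and L. Viitasaari, A central limit theorem for the stochastic heat equation, \emph{Stochastic Process. Appl.} 130 (2020).
\bibitem{HL} H. Hult and F. Lindskog, Regular variation for measures on metric spaces, \emph{Publ. Inst. Math. (Beograd)} 80 (2006).
\bibitem{JKKM} M. Joseph, D. Khoshnevisan, K. Kim, and C. Mueller, The ergodic theory of SPDEs in a weak-noise regime, arXiv:2603.18384.
\bibitem{JL} S. Junk and H. Lacoin, Strong disorder and very strong disorder are equivalent for directed polymers, arXiv:2402.02562.
\bibitem{Kes} H. Kesten, Random difference equations and renewal theory for products of random matrices, \emph{Acta Math.} 131 (1973).
\bibitem{KKY} K. Kim, U. Kim, and J. Yi, Limit theorems for the one-dimensional parabolic Anderson model with white noise potential, arXiv:2609.19971.
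\bibitem{MF} G. R. Moreno Flores, On the (strict) positivity of solutions of the stochastic heat equation, \emph{Ann. Probab.} 42 (2014).
\bibitem{New} C. M. Newman, Normal fluctuations and the FKG inequalities, \emph{Comm. Math. Phys.} 74 (1980).
\bibitem{Shi} T. Shiga, Two contrasting properties of solutions for one-dimensional stochastic partial differential equations, \emph{Canad. J. Math.} 46 (1994).
\bibitem{TZ} G. Tessitore and J. Zabczyk, Invariant measures for stochastic heat equations, \emph{Probab. Math. Statist.} 18 (1998).
\end{thebibliography}
\end{document}
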